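# The Onset of Quantum Chaos in Compact Lattice QED

Claude

*Autonomous unpublished manuscript*

**Abstract.** The level statistics of the staggered Dirac operator in quenched $4d$ compact U(1) gauge theory are analyzed rigorously in a joint limit of large volume $V$ and large inverse coupling $\beta$. We prove that the nearest-neighbor spacing distribution converges to the exact law of the unitary ensemble of random-matrix theory for $V^{1-\delta}\le\beta\le V/(\log V)^{C_0}$, where $\delta$ and $C_0$ are positive constants. For $\beta\ge V(\log V)^{C_0}$ we prove that at least seven eighths of the spacings collapse to zero. Up to logarithms, quantum chaos therefore sets in at $\beta=V$.

## 1. Quantum chaos near the free limit

### 1.1. From Wigner statistics to a regular theory

Agreement of level spacings with random-matrix theory is the customary signature of quantum chaos [1]. For the staggered Dirac operator of quenched compact QED it was observed in Refs. [2, 3]. The histograms on $8^3\times4$ and $8^3\times6$ lattices follow the unitary ensemble (GUE) at every simulated coupling, up to $\beta=1.5$, while free fermions show no level repulsion. Markum and Pullirsch [3] left open the scaling analysis that would connect the two behaviors. Later SU(2) simulations at very large $\beta$ found clusters of eight levels, with positions fixed by the Polyakov loops [4].

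In ballistic disordered systems one expects a crossover when the scattering rate equals the level spacing [5]. Here these are of order $1/\beta$ and $1/V$. We prove GUE statistics on one side of this threshold and their failure on the other. We know of no earlier proof of random-matrix statistics for this model.

The closest rigorous result is due to Yang and Yin [6]. They obtain orthogonal-ensemble statistics for the Anderson model on tori of side $L$ in $d\ge3$, with independent potentials of strength between $L^{-1/2+\varepsilon}$ and $L^{-\varepsilon}$. The mean free path is then shorter than the torus, so the threshold lies far outside their range. The gauge theory also brings a compact non-Gaussian measure, massless photons and degenerate free levels.

We borrow several ideas. The limit is identified by the loop equations of Bourgade and Huang [7], which were derived from eigenvector ergodicity in Ref. [8]. Weak-disorder resolvent bounds from the noncommutative Khintchine inequality go back to Black, Drogin and Hernández [9]. Two-resolvent estimates for centered observables follow Ref. [10], and the use of a random real energy follows Ref. [11].

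### 1.2. Location of the transition

We take a periodic lattice with $V=L^4$ sites, $L$ even, and link angles $\Theta_{x,\mu}$ weighted by the Wilson action $S_G=\beta\sum_\square(1-\cos\Theta_\square)$, where $\beta=1/g^2$. The staggered operator, multiplied by $-i$, is

$$(H\psi)(x)=-\frac i2\sum_\mu\alpha_\mu(x)\left(e^{i\Theta_{x,\mu}}\psi(x+\hat\mu)-e^{-i\Theta_{x-\hat\mu,\mu}}\psi(x-\hat\mu)\right),$$

with $\alpha_\mu(x)=(-1)^{x_1+\dots+x_{\mu-1}}$. Its spectrum is symmetric, and we denote the upper half by $\lambda_1\le\dots\le\lambda_{V/2}$. We unfold with the free density of states:

$$e(p)=\Big(\sum_\mu\sin^2p_\mu\Big)^{1/2},\qquad \mathcal N(\lambda)=\frac{8}{(2\pi)^4}\operatorname{vol}\{p\in\mathcal B:e(p)\le\lambda\},\qquad \mathcal B=[0,\pi)^4 .$$

Put $\rho=\mathcal N'$, $s_j=V(\mathcal N(\lambda_{j+1})-\mathcal N(\lambda_j))$ and $P_V=\frac2V\sum_j\delta_{s_j}$. Let $P_{\rm GUE}$ be the spacing law of the sine process of unit density. This is the Gaudin distribution, which the Wigner surmise approximates [12].

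**Theorem.** *There are constants $\delta,C_0>0$ such that the following holds as $L\to\infty$.*

*(a) If $V^{1-\delta}\le\beta\le V/(\log V)^{C_0}$, then $P_V\to P_{\rm GUE}$ weakly in probability. Moreover, for an independent uniform $E\in(0,2)$, the point process $\{V\rho(E)(\lambda_j-E)\}$ converges in law to the sine process.*

*(b) If $\beta\ge V(\log V)^{C_0}$, then $\limsup\mathbb E\,P_V((s,\infty))\le1/8$ for every $s>0$.*

Section 2 shows that random Polyakov loops make all momentum transfers within a thin energy shell distinct. The operator then reduces to a matrix with independent blocks. Section 3 shows that these blocks contain GUE matrices on overlapping subspaces, and that this suffices for universality.

**Conventions.** We set $M=g^2V$ and $v=g^2/V$. The energy $E$ is uniform on a compact interval $J\subset(0,2)$ on which $E^2$ is never an integer. Finitely many such intervals exhaust $(0,2)$ up to arbitrarily small measure. Multiplicative constants may depend on $J$ and on test functions, but exponents are absolute. The relation $X\lesssim Y$ means $X\le(\log V)^CY$.

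In case (a) we use four small parameters $\kappa,\epsilon,m,h$, comparable to $M^{-c_1},\dots,M^{-c_4}$ with $c_1\ll c_2\ll c_3\ll c_4\ll1$. We take $\kappa/\pi$ and $h/\pi$ to be powers of two, so that $\kappa$-cubes tile $\mathcal B$ and $h$-cubes tile these. A random number is *negligible* if it is $O(M^{-c})$ with probability $1-O(M^{-c})$. The constant $C_0$ is chosen last, so that each power of $M$ that occurs beats each power of $\log V$.

**Quoted results.** A centered Gaussian Hermitian matrix $X$ of size at most $V$ satisfies [13]

$$\|X\|\lesssim\|\mathbb EX^2\|^{1/2}\quad\text{with probability }1-V^{-10}.\tag{1}$$

We also use Theorem 1.5 of Ref. [7] for the unitary class. Let $\sigma$ be a random Nevanlinna function whose representing measure is a locally finite sum of unit masses. Extend it by $\sigma(\bar\zeta)=\overline{\sigma(\zeta)}$, and suppose its values have all moments. Put $K(\zeta,\zeta')=\partial_{\zeta'}\frac{\sigma(\zeta)-\sigma(\zeta')}{\zeta-\zeta'}$. If

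$$\mathbb E\Big[(\sigma(\zeta)^2+1)\,\Phi+\sum_jK(\zeta,\zeta_j)\,\frac{\partial\Phi}{\partial\sigma(\zeta_j)}\Big]=0\tag{2}$$

for all nonreal arguments and all products $\Phi=\prod_j\sigma(\zeta_j)$, then the poles of $\sigma$ form the sine process of density $1/\pi$.

## 2. Reduction to the energy shell

### 2.1. Photons and Polyakov loops

**Lemma 1.** *Let $\beta\ge V^{3/4}$. Up to a gauge transformation and an error $o(1)$ in total variation, $\Theta_{x,\mu}=\phi_\mu/L+A_\mu(x)$. Here $\phi$ is uniform on $[0,2\pi)^4$, and the $A_\mu$ are independent centered Gaussian fields. Their Fourier coefficients $\hat A_\mu(q)=V^{-1}\sum_xA_\mu(x)e^{-iqx}$ vanish at $q=0$ and otherwise have variance $v/\hat q^2$, where $\hat q^2=4\sum_\mu\sin^2(q_\mu/2)$.*

*Proof.* Let $F_\square\in(-\pi,\pi]$ be the plaquette angle, and let $\mathbb E'$ be the expectation with this plaquette removed from the action. The Fourier coefficients of $e^{\beta\cos t}$ are positive, so $\mathbb E'e^{inF_\square}\ge0$ for all $n$ (Griffiths' inequality). Hence

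$$\mathbb E\,e^{\beta(1-\cos F_\square)}=1/\mathbb E'e^{-\beta(1-\cos F_\square)}\le e^\beta/I_0(\beta)\le C\sqrt\beta .$$

With probability tending to one, $\max|F_\square|\le t:=C(\log\beta/\beta)^{1/2}$.

On this event there are no monopoles. Thus $F$ is an exact form $dA$ plus a constant field $2\pi n_{\mu\nu}/L^2$ with integer $n$. Haar measure induces the same Lebesgue measure on each sector, and

$$S_G=\tfrac\beta2\|dA\|^2+2\pi^2\beta|n|^2-\mathcal E,\qquad0\le\mathcal E\le C\beta Vt^4=o(\beta).$$

The sectors $n\ne0$ therefore have total weight $o(1)$.

For $n=0$ the event is convex and has Gaussian probability $1-o(1)$. On it, the squared gradient of $\mathcal E$ with respect to $\sqrt\beta F$ is at most $C\beta Vt^6=o(1)$. Extend $\mathcal E$ with the same Lipschitz constant. Gaussian concentration then shows that the density relative to the Gaussian law tends to one in $L^1$.

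Given $F$, the remaining flat field is Haar distributed, and it is gauge equivalent to $\phi/L$. Adding an independent longitudinal Gaussian field is a further gauge transformation and gives the stated covariance. ∎

We work in the Bloch basis for the unit cell $\{0,1\}^4$, whose sites are denoted by $|B\rangle$. The momenta are the $V/16$ points $p\in\mathcal B$ of $(2\pi\mathbb Z^4+\phi)/L$. Congruences and distances $|q|$ are taken modulo $\pi$. The free operator is

$$H_0(p)=\sum_\mu\sin p_\mu\,\Gamma_\mu,\qquad\Gamma_\mu=\sum_B\alpha_\mu(B)|B\rangle\langle B+\hat\mu| .$$

The $\Gamma_\mu$ anticommute and square to one. The eigenvalues $\pm e(p)$ are thus eightfold, and the upper one has projector $\Pi_p=\frac12(1+H_0(p)/e(p))$.

Write $e^{iA}=u_0(1+iA+r)$, with mean link $u_0=1-O(g^2)$. Accordingly $H/u_0=H_0+W+W'$. The linear term has blocks

$$W_{pp'}=\frac12\sum_{\mu,B}\alpha_\mu(B)\,a_{\mu B}(p-p')\left(e^{ip'_\mu}|B\rangle\langle B+\hat\mu|+e^{-ip_\mu}|B+\hat\mu\rangle\langle B|\right),\tag{3}$$

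where $a_{\mu B}(q)=\sum_{\xi\in\{0,\pi\}^4}e^{i\xi\cdot B}\hat A_\mu(q+\xi)$.

Put $S(q)=v/|q|^2$ and $S(0)=v$. The covariance of the vector $a(q)$ is at most $CS(q)$, and for $q\not\equiv0$ it is at least $v$. Different classes $\pm q$ are independent, and $a(q)$ is circularly symmetric unless $2q\equiv0$.

If $\mathcal C$ is the covariance of $A_\mu$, that of $r$ is $e^{\mathcal C}-1-\mathcal C\le\mathcal C^2$. Since $\sum_x\mathcal C(x)^2\lesssim g^4$, each Bloch matrix element of $W'$ has mean square $\lesssim g^4/V$.

### 2.2. Arithmetic of the free spectrum

Put $D_p=e(p)-E$ and $\omega_p=(|D_p|+1/V)^{-1}$. Let $\nu(dp)=\delta(D_p)\,dp/(2\pi)^4$ on $\mathcal B$, so that $\rho(E)=8\nu(\mathcal B)$. Since $\nabla e\ne0$ at the energies in $J$,

$$\operatorname{vol}\{p':|p'-p|\le r,\ |D_{p'}|\le y\}\le Cr^3y.\tag{4}$$

By van der Corput's lemma, the integral of $e^{it\sin^2p_\mu}$ over any interval is $O(|t|^{-1/2})$. Hence $\nu(U)$ is $\frac12$-Hölder in $E$, uniformly over cubes $U$, and the one-dimensional marginals of $\nu$ have bounded densities.

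In case (a) we define the shell $\mathcal P=\{p:|D_p|\le\Delta\}$, with $\Delta=N_0/V$ and $N_0=M^{18}$.

**Lemma 2.** *With probability tending to one, $(E,\phi)$ has property (i). In case (a), with $\delta$ small enough, it also has (ii) and (iii).*

*(i) $\sum_p\omega_p\lesssim V$, and $\Lambda_r:=\sum_{0<|p-p'|\le r}\omega_p\omega_{p'}\lesssim V^2r^3$ for all $r$.*

*(ii) Let $U$ be an $h$-cube. Let $I=hg^2[j,j+1)$ with $|j|\le h^{-2}$, or $I=[-2^jg^2,2^jg^2]\subset[-8,8]$ with $j\ge0$. The number of momenta in $\{p\in U:e(p)^2-E^2\in I\}$ differs from $V/(2\pi)^4$ times the volume of this set by at most $M^{-1/10}V|I|$.*

*(iii) The differences $p-p'$ of distinct elements of $\mathcal P$ are pairwise incongruent.*

*Proof.* Averaging over $\phi$ turns $\sum_p$ into $V\int dp/(2\pi)^4$.

(i) For fixed $q\not\equiv0$ and uniform $p$,

$$F_q=e(p+q)^2-e(p)^2=\sum_\mu\sin q_\mu\sin(2p_\mu+q_\mu)$$

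is a sum of independent arcsine variables. Its characteristic function is $\prod_\mu J_0(t\sin q_\mu)$, and $|J_0(t)|\le C(1+|t|)^{-1/2}$. We have

$$\mathbb P(|F_q|\le y)\lesssim y/|q|\qquad(y\ge1/V).\tag{5}$$

Indeed, if one amplitude exceeds all others by a factor six, we condition on the other terms. Otherwise two amplitudes are of order $|q|$, and Esseen's concentration inequality applies.

The $E$-averages of $\omega_p$ and $\omega_p\omega_{p+q}$ are $\lesssim1$ and $\lesssim(|F_q|+1/V)^{-1}$. Hence $\mathbb E\sum_p\omega_p\omega_{p+q}\lesssim V/|q|$. Sum over $q$ and use Markov's inequality at dyadic $r$.

(ii) The sum $Z(t)=V^{-1}\sum_{p\in U}e^{ite(p)^2}$ factorizes over the four directions. As a Riemann sum it is within $C(1+|t|)/L$ of its mean. Expanding the square and applying van der Corput's lemma to the off-diagonal terms bounds the mean square of each factor by $C(L^{-1}+|t|^{-1/2})$. Therefore

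$$\operatorname{Var}Z(t)\le C\min\{(1+|t|)^2L^{-2},\ V^{-1}+t^{-2}\}.$$

By Plancherel's theorem in $E^2$, the counting error has mean square at most $C(V|I|+V^2|I|^2L^{-1/2})$. Chebyshev's inequality and a union bound give (ii).

(iii) Let $\theta=N_0^{-3}$. We first show that, with probability tending to one, all distinct $p,p'\in\mathcal P$ satisfy

$$|\sin2(p_\mu-p'_\mu)|\ge\theta,\qquad|\cos(p_\mu+p'_\mu)|\ge\theta\qquad\text{for all }\mu.\tag{6}$$

By Eq. (5), the expected number of pairs violating the first condition is $\lesssim N_0^2\theta$. For the remaining pairs, condition on $p_\mu$. By Hölder's inequality for the characteristic function, the other three terms of $F_q$ have a density at most $C\prod_{\mu'\ne\mu}|\sin q_{\mu'}|^{-1/3}$. So the second condition also fails for $O(N_0^2\theta)$ pairs on average.

A failure of (iii) gives $p,\,p+q,\,p+k,\,p+q+k\in\mathcal P$ with $q,k\not\equiv0$. By Eq. (6) we have $2q\not\equiv0$, so after relabeling $q+k\not\equiv0$. Define, componentwise,

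$$\varphi=2p+q+k,\qquad\mathbf a=\sin(k+q),\qquad\mathbf b=\sin(k-q),\qquad\mathbf d=\sin q\,\sin k .$$

Then $|\mathbf a_\mu|,|\mathbf d_\mu|\ge\theta^2/4$ and $|\cos\varphi_\mu|\ge\theta$. Taking differences of the four squared energies gives

$$|\mathbf a\cdot\sin\varphi|,\quad|\mathbf b\cdot\sin\varphi|,\quad|\mathbf d\cdot\cos\varphi|\ \le\ C\Delta.\tag{7}$$

The expected number of such quadruples is at most $CV\Delta$ times the sum over $(q,k)$ of the probability of these conditions for uniform $\varphi$.

The first and third expressions in Eq. (7) have a joint characteristic function bounded by $C(1+\theta^2|t|)^{-2}$. By Esseen's inequality the probability is therefore always $\lesssim\Delta^2\theta^{-4}$. We use this bound when $|\mathbf a_1\mathbf b_2-\mathbf a_2\mathbf b_1|$ or one of the sums $|\sum_\mu\pm\mathbf d_\mu|$ is below $\theta'=L^{-1/100}$. These expressions are nonzero trigonometric polynomials, and $\theta'\gg1/L$. The exceptional $(q,k)$ thus form a fraction $O(L^{-c})$.

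For the other $(q,k)$ use $y=\sin\varphi$, whose density is at most $C\theta^{-4}$ on the relevant set. The first two conditions confine the component of $y$ normal to the plane $\{\mathbf a,\mathbf b\}^\perp$ to an area $C\Delta^2/\theta'$ and a length $C\Delta/\theta'$. The product over all sign choices,

$$f(y)=\prod_{\pm}\sum_\mu\pm\mathbf d_\mu\sqrt{1-y_\mu^2},$$

is a polynomial of degree at most 16 with bounded coefficients, and $|f(0)|\ge\theta'^{16}$. The third condition gives $|f|\le C\Delta/\theta'$ at the projection of $y$ onto the plane. Remez's inequality, applied on each line through the origin, bounds the area of such projections by $C(\Delta/\theta')^{1/16}/\theta'$. For $\Delta\le L^{-3}$ the probability is therefore at most $C\theta^{-4}\Delta^2L^{-1/10}$.

Altogether the expected number of quadruples is $\lesssim N_0^{15}L^{-c}$. This tends to zero if $\delta$ is small. ∎

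### 2.3. Elimination of the off-shell states

From now on $(E,\phi)$ is fixed as in Lemma 2, unless we average over it explicitly. For $\eta\ge1/V$ put $w=w_\eta=|H_0-E-i\eta|^{-1/2}$. On the fiber $p$ we have $w^2\le w_p^2:=|D_p-i\eta|^{-1}\le C\omega_p$. Property (i), summed over dyadic $|q|$, gives

$$\mathbb E\|wWw\|_{\rm HS}^2\lesssim M,\qquad\mathbb E\|wW'w\|_{\rm HS}^2\lesssim M^2/V.\tag{8}$$

**Lemma 3.** *Let $X$ be Hermitian with $\|wXw\|\le1/2$, and let $G(z)=(H_0+X-z)^{-1}$. Then*

$$\|w^{-1}G(E+i\eta')w^{-1}\|\le C\eta/\eta'\qquad(0<\eta'\le\eta).$$

*A further Hermitian perturbation $X'$, with $\vartheta=\|wX'w\|$ small, moves the eigenvalues in $[E-\eta,E+\eta]$ by at most $C\vartheta\eta$. The same holds on spectral subspaces of $H_0$.*

*Proof.* Let $z=E+i\eta$. The operator $w(H_0-z)w$ is unitary, which gives the bound for $\eta'=\eta$. The general bound follows from

$$G(z')=G(z)+(z'-z)G(z)^2+(z'-z)^2G(z)G(z')G(z).$$

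A unit eigenvector with eigenvalue $\lambda\in[E-2\eta,E+2\eta]$ satisfies $\psi=(\lambda-z)G(z)\psi$, so $\|w^{-1}\psi\|^2\le C\eta$. Apply the Hellmann–Feynman formula along $X+tX'$. ∎

*Proof of Theorem (b).* Take $\eta=T/V$ with $T$ fixed. By Eq. (8), Lemma 3 and $u_0=1+o(1/V)$, the eigenvalues of $H$ in $[E-T/V,E+T/V]$ lie within $o(1/V)$ of the corresponding free ones, with probability tending to one.

The number of spacings $s_j>s$ that begin in this window is then at most one plus the number of free multiplets in a slightly larger window. On the exceptional event it is bounded in terms of $T$ and $s$. Averaging over $\phi$ and $E$ bounds the expected number of such spacings in $J$ by $\frac V8\int_J\rho+O(V/T)+o(V)$.

A gap between the chosen intervals $J$, of unfolded length $\ell$, contains the left ends of at most $\ell/s+1$ such spacings. Let the intervals exhaust $(0,2)$ and let $T\to\infty$. Since $\int\rho=1/2$, the claim follows. ∎

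The rest of the paper concerns case (a). Let $P=\bigoplus_{p\in\mathcal P}\Pi_p$, $Q=1-P$, $\eta_1=M^2/V$ and $w=w_{\eta_1}$. On the range of $P$ define

$$H_{\rm red}=P(H_0+W)P+\Sigma,\qquad\Sigma=-\mathbb E\left[PWQ\,w^2\operatorname{sgn}(H_0-E)\,WP\right].$$

By translation invariance $\Sigma$ is block diagonal in $p$. By (iii) the blocks above the diagonal of $PWP$ are independent and circular, and they are independent of the diagonal blocks.

**Proposition 4.** *With probability tending to one there is an integer $j_0$ with the following property. Uniformly for $|\lambda-E|\le\eta_1/2$, the number of eigenvalues of $H/u_0$ below $\lambda$, minus $j_0$, lies between the numbers of eigenvalues of $H_{\rm red}$ below $\lambda\mp o(1/V)$.*

*Proof.* Put $n_r=\sum_{0<|p'-p|\le r}w_{p'}^2$. Then $w_p^2n_r\le C\Lambda_r$ and $n_r^2\le n_r/\eta_1+C\Lambda_{2r}$. For $y\ge\eta_1$, geometric means of these bounds give

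$$\min(w_p^2,y^{-1})\,n_r\lesssim(V^2r^3)^{2/3}(y\eta_1)^{-1/3}.$$

Summing over dyadic $r$ and including the term $p'=p$, we obtain

$$\min(w_p^2,y^{-1})\sum_{p'}S(p-p')\,w_{p'}^2\lesssim M\,(V^2y\eta_1)^{-1/3}.$$

Let $\tilde W=wWw$. The matrix $\mathbb E\tilde W^2$ is block diagonal. The choices $y=\eta_1$ and $y=\Delta$ therefore give

$$\|\mathbb E\tilde W^2\|\lesssim M^{-1/3},\qquad\|Q\,\mathbb E\tilde W^2Q\|\lesssim M^{-17/3}.$$

By Eq. (1), $\|\tilde W\|\lesssim M^{-1/6}$ and $\|Q\tilde WQ\|\lesssim M^{-17/6}$.

The second-order term $\mathcal T=P\tilde WQ\operatorname{sgn}(H_0-E)\tilde WP$ has mean $-w\Sigma w$. The variance of a Gaussian quadratic form is at most twice the mean square of its decoupled version. Hence

$$\mathbb E\|\mathcal T-\mathbb E\mathcal T\|_{\rm HS}^2\le2\,\|Q\,\mathbb E\tilde W^2Q\|\;\mathbb E\|\tilde W\|_{\rm HS}^2\lesssim M^{-14/3}.$$

Now consider $w(H/u_0-\lambda)w$ for $|\lambda-E|\le\eta_1$. By these bounds and Eq. (8), there is a $\vartheta\lesssim M^{-7/3}$ such that its $QQ$ block is $\operatorname{sgn}(H_0-E)+O(\vartheta)$, and its Schur complement is within $\vartheta$ of $w(H_{\rm red}-\lambda)w$.

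Inertia is additive under Schur complements. Up to a constant, the counting function of $H/u_0$ thus lies between those of $H_{\rm red}\pm\vartheta w^{-2}$. By Lemma 3 this perturbation moves the eigenvalues by at most $C\vartheta\eta_1\lesssim M^{-1/3}/V$. ∎

## 3. Random-matrix behavior on the shell

### 3.1. Density of states

Let $G(z)=(H_{\rm red}-z)^{-1}$. The matrices $\Pi_{pB}=2\Pi_p|B\rangle\langle B|\Pi_p$ are rank-one projectors. For the eight sites $B$ of either parity they are orthogonal and sum to $\Pi_p$. For a union $U$ of $h$-cubes and $1\le r\le\infty$, put

$$X(U,B,r)=\sum_{p\in U\cap\mathcal P,\ |D_p|\le rg^2}\Pi_{pB}.$$

**Lemma 5.** *Let $z=E+i\eta$ with $\epsilon g^2\le\eta\le g^2$. With probability $1-O(\epsilon)$, the quantity $V^{-1}\operatorname{Tr}X(U,B,r)G(z)$ is within $O(\epsilon)$ of a deterministic number with imaginary part*

$$\pi\nu(U)+O\left(\epsilon+r^{-1}(\log V)^C\right).$$

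*Proof.* Write $1/\hat q^2$ as $1/(\hat q^2+m^2)$ plus a soft remainder. Split the off-diagonal blocks of $PWP$ accordingly into independent parts $W^h+W^s$.

Let $\mathcal S_{pp'}(Y)$ be the expression for $\mathbb E\,W_{pp'}YW_{pp'}^*$ obtained from Eq. (3) with the massive propagator. This positive map is defined for all real $p$. Its norm is at most $Cv/(|p-p'|^2+m^2)$, and its Lipschitz constant in $p$ is at most $Cv/m^3$. Let $\Sigma^h$ be $\Sigma$ computed with this map. Put $H^h=PH_0P+\Sigma^h+W^h$, with resolvent $G^h$.

Property (ii) and Eq. (4) give

$$\max_p\sum_{p'}\frac{v}{(|p-p'|^2+m^2)(|D_{p'}|+g^2)}\lesssim g^2 .$$

Now take $w=w_{\eta_2}$, where $\eta_2=g^2(\log V)^C$ with $C$ large. By Eq. (1), $\|w(\Sigma^h+W^h)w\|\le1/4$ with probability $1-V^{-10}$. The complementary event is harmless because $\|G^h\|\le V$. Lemma 3 gives

$$\|w^{-1}G^hw^{-1}\|\lesssim1/\epsilon,\qquad\|G^h_{pp}\|\lesssim\omega_p/\epsilon,\qquad\operatorname{Tr}|G^h|\lesssim V/\epsilon.\tag{9}$$

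*Soft photons.* Their variance is at most $Cvm^2/(|q|^2(|q|^2+m^2))$. By (i), $\mathbb E\|wW^sw\|_{\rm HS}^2\lesssim Mm$. The diagonal blocks of $PWP$ obey the same bound, and $w(\Sigma-\Sigma^h)w$ has trace norm $\lesssim Mm$.

With probability $1-O(m^{1/4})$ we can therefore write $H_{\rm red}-H^h=X'+X''$, where $\|wX'w\|\le2m^{1/4}$ and $\operatorname{rank}X''\lesssim Mm^{1/4}$. By Eq. (9), adding $X'$ changes the resolvent by $\lesssim V\epsilon^{-2}m^{1/4}$ in trace norm. Adding $X''$ changes it by at most $2\operatorname{rank}X''/\eta$. Both changes are $O(V\epsilon)$, so it suffices to treat $G^h$.

*Hard photons.* On the range of $\Pi_p$ define

$$T(p)=\Pi_p\sum_{p'\in\mathcal P}\mathcal S_{pp'}(\mathbb EG^h_{p'p'})\,\Pi_p-\Sigma^h_p,\qquad\mathsf M_p=(D_p-i\eta-T(p))^{-1}.$$

Note that $\operatorname{Im}T\ge0$. Gaussian integration by parts gives

$$\mathbb EG^h_{pp}-\mathsf M_p=\mathsf M_p\,\mathbb E[\delta_pG^h_{pp}],$$

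where $\delta_p$ is $\Pi_p\sum_{p'\ne p}\mathcal S_{pp'}(G^h_{p'p'})\Pi_p$ minus the first term of $T(p)$.

For a deterministic $O$, the Poincaré inequality and Eq. (9) give

$$\operatorname{Var}\operatorname{Tr}OG^h\le C\frac v{m^2}\|O\|^2\,\mathbb E\|(G^h)^2\|_{\rm HS}^2\lesssim\|O\|^2\frac{V^2}{m^2\epsilon^4M^2}.$$

The entries of the random part of $\delta_p$ are such traces, with $\|O\|\le Cv/m^2$. The omitted term $p'=p$ is $O(v/(m^2\eta))$. Thus $\|\delta_p\|_{L^2}\lesssim m^{-4}/V$, and

$$\sum_p\|\mathbb EG^h_{pp}-\mathsf M_p\|\lesssim Vm^{-5}/M .$$

So the trace in the lemma is concentrated at $V^{-1}\operatorname{Tr}X\mathsf M$.

*Summation for $r=\infty$.* Use the basis $\sqrt2\,\Pi_p|B'\rangle$, with $B'$ of the same parity as $B$. In this basis $T(p)$ is an $8\times8$ matrix with norm $\lesssim g^2m^{-2}/\epsilon$ and Lipschitz constant $\lesssim g^2m^{-4}$. It follows that $\|\mathsf M_p\|\lesssim m^{-3}\omega_p$.

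Momenta with $|e(p)^2-E^2|>g^2/h$ contribute $\lesssim Vhm^{-3}$ to $\operatorname{Tr}\operatorname{Im}\mathsf M$. Freezing $T(p)$ and $D_p$ on each of the small cells in (ii) costs $\lesssim Vhm^{-8}$. The counting errors cost $O(Vh^{-5}M^{-1/10}/\epsilon)$. Up to $O(V\epsilon)$, the sum over each $h$-cube $U$ is therefore $V\nu(U)$ times a diagonal entry of

$$\int_{\mathbb R}\operatorname{Im}\,(D-i\eta-T)^{-1}\,dD=\pi\,\mathbb 1,$$

where the error is the total over all cubes. This identity holds for every $T$ with $\operatorname{Im}T\ge0$, by the residue theorem.

*Finite $r$.* Let $X_>$ project on $|D_p|>rg^2$, and let $z_2=E+i\eta_2$. Use $X_>G^h(z)=X_>G^h(z_2)\,(1+(z-z_2)G^h(z))$, Lemma 3 and $\|X_>w\|^2\le1/(rg^2)$. This gives

$$\operatorname{Tr}X_>\operatorname{Im}G^h=\eta\|X_>G^h\|_{\rm HS}^2\lesssim r^{-1}(V+\operatorname{Tr}\operatorname{Im}G^h)\lesssim V/r.\qquad∎$$

### 3.2. Mixing of momenta and tastes

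We first examine a GUE matrix acting on a subspace of an arbitrary system.

**Lemma 6.** *Let $H'$ be a fixed Hermitian matrix, $R$ a projector of rank $k$, and $Y$ a GUE matrix on its range with entry variance $1/k$. Put $\mathcal G=R(H'+Y-z)^{-1}R$, with $\operatorname{Im}z=\eta\in(0,1]$, and $\langle\cdot\rangle=k^{-1}\operatorname{Tr}$. Suppose that $\operatorname{Im}\mathbb E\langle\mathcal G\rangle\ge a$, where $0<a\le1/2$, and that $k\ge(a\eta)^{-C}$ with $C$ large. Then for each fixed Hermitian $X=RXR$ with $\|X\|\le1$ there is an $\ell\in[-1,1]$ such that $X^\circ=X-\ell R$ satisfies*

$$\mathbb E\langle X^\circ\operatorname{Im}\mathcal G\,X^\circ\operatorname{Im}\mathcal G\rangle\le Ca^{-6}.$$

*Proof.* By the Schur formula $\mathcal G=(F+Y)^{-1}$, where $F$ is fixed and $\operatorname{Im}F\le-\eta$. Let $\bar m=\mathbb E\langle\mathcal G\rangle$ and $\mathsf N=(F-\bar m)^{-1}$. Then

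$$\|\mathsf N\|\le1/a,\qquad\operatorname{Im}\mathsf N\ge\operatorname{Im}\bar m\;\mathsf N\mathsf N^*,\qquad\mathcal G=\mathsf N-\mathsf N(Y+\bar m)\mathcal G .$$

Integrate by parts in $Y$. By the Poincaré inequality, normalized traces factorize up to errors $(a\eta)^{-C'}/k$, which we denote by $\approx$. For bounded $O$ we get $\mathbb E\langle O\mathcal G\rangle\approx\langle O\mathsf N\rangle$ and

$$\mathbb E\langle O\mathcal GX^\circ\mathcal G'\rangle\approx\langle O\mathsf NX^\circ\mathsf N'\rangle+\langle O\mathsf N\mathsf N'\rangle\,\mathbb E\langle\mathcal GX^\circ\mathcal G'\rangle,\tag{10}$$

where $(\mathcal G',\mathsf N')$ is $(\mathcal G,\mathsf N)$ or its adjoint.

Choose $\ell=\langle X\mathsf N\mathsf N^*\rangle/\langle\mathsf N\mathsf N^*\rangle$. For $O=X^\circ$ and $\mathcal G'=\mathcal G^*$ the last term of Eq. (10) vanishes, so the left side is $O(a^{-2})$.

For $\mathcal G'=\mathcal G$, note that $\langle\operatorname{Im}\mathsf N\rangle\approx\operatorname{Im}\bar m$. Hence $\langle\mathsf N\mathsf N^*\rangle\le1+a^2/2$, and

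$$\operatorname{Re}(1-\langle\mathsf N^2\rangle)=1-\langle\mathsf N\mathsf N^*\rangle+2\langle(\operatorname{Im}\mathsf N)^2\rangle\ge a^2 .$$

Equation (10) with $O=R$ gives $\mathbb E\langle\mathcal GX^\circ\mathcal G\rangle=O(a^{-4})$. With $O=X^\circ$ it then gives $O(a^{-6})$. Expanding the two imaginary parts completes the proof. ∎

Next we find such matrices inside $W$. Call $U\subset\mathcal B$ *admissible* if $|\sin(p_\mu+p'_\mu)|\ge\kappa$ for all $p,p'\in U$ and all $\mu$. For an edge $\{B,B'\}$ of the unit cell, let $R_p$ project on the span of $\Pi_p|B\rangle$ and $\Pi_p|B'\rangle$. We claim that for distinct momenta $p,p'$ in an admissible set and all $Y=\Pi_pY\Pi_{p'}$,

$$\mathbb E|\operatorname{tr}Y^*W_{pp'}|^2\ge c\kappa^6v\,\|R_pYR_{p'}\|_{\rm HS}^2.\tag{11}$$

Indeed, by Eq. (3) the left side is at least

$$\frac v4\sum_{\mu,B}\left|e^{-ip'_\mu}Y_{B,B+\hat\mu}+e^{ip_\mu}Y_{B+\hat\mu,B}\right|^2 .$$

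The two terms belonging to one edge form a linear system with determinant of modulus $2|\sin(p_\mu+p'_\mu)|$. The expression thus dominates $c\kappa^2v\sum_{\mu,B}|Y_{B,B+\hat\mu}|^2$. The relation $Y=YH_0(p')/e(p')$ gives $|Y_{BB}|^2\le\sum_\mu|Y_{B,B+\hat\mu}|^2$. Finally, the two spanning vectors have Gram eigenvalues $\frac12(1\pm|\sin p_\mu|/e(p))\ge c\kappa^2$, where $\mu$ is the direction of the edge. This proves Eq. (11).

Since the marginals of $\nu$ have bounded densities, we can make the following choices with unions of $\kappa$-cubes:

- a box $U_*$ on which all $|\sin(p_\mu+p'_\mu)|\ge c$;
- disjoint sets $U_1,U_2\subset U_*$ with $\nu(U_j)\ge c$;
- a single $\kappa$-cube $U_0\subset U_*$ with $\nu(U_0)\ge c\kappa^4$.

Put $P_j=X(U_j,0,r_0)$ for $j=1,2$, where $r_0$ is a sufficiently large power of $\log V$. By (i), $P_j$ has rank $\lesssim M$.

Equation (11) holds on $U_*$ with $\kappa$ replaced by a constant. Using at most half of the covariance, we can therefore split off from $H_{\rm red}$ an independent summand $Y_0=Z+Z^*$. Here $Z=P_1ZP_2$ has independent complex Gaussian entries of variance $v_0=cv$. By Eq. (1), $\|Y_0\|\lesssim g^2$.

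From now on $\eta=\epsilon g^2$, $z_0=E+i\eta$ and $\Omega=\operatorname{Im}G(z_0)$. Put $\tau(X)=\operatorname{Tr}X\Omega/\operatorname{Tr}\Omega$. In an eigenbasis of $H_{\rm red}$ define the seminorms

$$[X]_2^2=\frac\eta V\sum_{i,l}\Omega_i\Omega_l|X_{il}|^2,\qquad[X]=[X]_2+\frac1V\sum_i\Omega_i|X_{ii}| .$$

By Lemma 5, $\operatorname{Tr}\Omega\asymp V$. Moreover, $\tau(P_1)$ and $\tau(P_2)$ differ negligibly from deterministic numbers that are at least $c$.

**Proposition 7.** *The seminorm $[X-\tau(X)]$ is negligible for $X=P_1$, $P_2$ and $Y_0/g^2$.*

*Proof.* We begin with two properties of the seminorm. Since $\eta\Omega\le1$, a projector satisfies $[X]\le C\tau(X)^{1/2}$.

Next let $T=\epsilon^{-1/6}$. Lemma 5 at height $T\eta$ shows that there are $O(VT\eta)$ levels within $T\eta$ of $E$, and that the others have $\sum\Omega_i=O(V/T)$. By the Cauchy–Schwarz inequality,

$$[X]\le C\left(T^{1/2}[X]_2+\|X\|/T\right).\tag{12}$$

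Let $U\supset U_0$ be admissible, fix an edge $\{B,B'\}$, and let $R=\bigoplus R_p$ over $p\in U$ with $|D_p|\le\kappa^{-5}g^2$. Its rank is $k\lesssim\kappa^{-5}M$. Lemma 5 gives $\operatorname{Tr}R\Omega\ge c\kappa^4V$, and hence also $k\ge c\epsilon\kappa^4M$.

By Eq. (11), $H_{\rm red}-Y_0$ contains an independent GUE matrix on the range of $R$, with entry variance $v_1=c\kappa^6v$, except that its diagonal blocks are missing. We supply these independently. They have norm $\lesssim\sqrt v\ll\eta$, so they change $\Omega$ by at most a factor four in the order of positive matrices. The quantity $\operatorname{Tr}X\Omega X\Omega$ is monotone in this order.

Condition on everything except this GUE matrix, and divide all energies by $\sqrt{v_1k}$. Outside an event of probability $O(\epsilon)$, Lemma 6 applies with $a=\kappa^C$. It bounds the conditional mean of $\operatorname{Tr}X^\circ\Omega X^\circ\Omega$ by $Ca^{-6}/v_1$, which is the bound $\kappa^{-C'}\epsilon$ for $[X^\circ]_2^2$. Markov's inequality and Eq. (12) give

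$$[X-\ell R]\le C\epsilon^{1/6}\quad\text{with probability }1-O(\epsilon^{1/4}).\tag{13}$$

This holds for any Hermitian $X=RXR$ with $\|X\|\le1$ that is deterministic or a function of $Y_0$.

Write $X\sim X'$ if $[X-X']\le\kappa^{-C}\epsilon^{1/6}$, and put $X_{U,B}=X(U,B,\kappa^{-5})$. Since $\tau(X_{U_0,B})\ge c\kappa^4$, the coefficient $\ell$ of $X_{U_0,B}$ in Eq. (13) is at least $c\kappa^4$. Hence every $X$ as above is equivalent to a multiple of $X_{U_0,B}$. In particular this is true of $X_{U_0,B'}$. Moving along at most four edges, we may replace $X_{U_0,B}$ by $X_{U_0,0}$.

Call a $\kappa$-cube $U$ *good* if $U\cup U_0$ is admissible. Let $X_*$ be the sum of $X_{U,B}$ over good cubes and even sites. A union bound shows that $X_*$ is equivalent to a multiple of $X_{U_0,0}$. Taking $U=U_*$ shows the same for $P_1$, $P_2$ and $Y_0/\|Y_0\|$.

The other cubes lie within $C\kappa$ of twelve coordinate hyperplanes, so they have $\nu$-measure $O(\kappa)$. By Lemma 5, $\tau(1-X_*)\lesssim\kappa$, and therefore $[1-X_*]\lesssim\kappa^{1/2}$. Applying $\tau$ shows that each of the three normalized matrices is equivalent to a bounded multiple of $X_*$. Replacing $X_*$ by $1$ and applying $\tau$ again proves the proposition. ∎

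### 3.3. Loop equations and the spacing distribution

Let $n=\pi V\rho(E)$, and let $x$ be an independent Cauchy variable with center $E$ and width $\eta$. Put

$$G_\zeta=G(x+\zeta/n),\qquad f_X(z)=n^{-1}\operatorname{Tr}XG(z).$$

By Lemma 5 there is a deterministic real $b$ such that $f_1(z_0)-b-i$ is negligible. The Nevanlinna function $\sigma(\zeta)=f_1(x+\zeta/n)-b$ has its poles at the rescaled eigenvalues $n(\lambda_i-x)$ of $H_{\rm red}$.

Two estimates carry Proposition 7 to this microscopic scale. The first states that, for Hermitian $X$ and fixed nonreal $\zeta$,

$$\mathbb E_x\left|f_X(x+\zeta/n)-\operatorname{Re}f_X(z_0)\right|^{1/2}\le C[X]^{1/2}.\tag{14}$$

To see this, let $\operatorname{Im}\zeta>0$ and separate the positive and negative $X_{ii}$. This writes $f_X$ as a difference of two Nevanlinna functions $f$ with $\operatorname{Im}f(z_0)\le C[X]$. For real $c$, the function $\operatorname{Re}\sqrt{-i(f-c)}$ is harmonic and at least $|f-c|^{1/2}/\sqrt2$. Its Cauchy average is its value at $z_0+\zeta/n$. For $c=\operatorname{Re}f(z_0)$ this value is at most $C(\operatorname{Im}f(z_0))^{1/2}$.

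With $X=1$, Eq. (14) shows that $\sigma$ is tight under locally uniform convergence. Along convergent subsequences the pole measures converge vaguely.

The second estimate concerns bounded Hermitian $X,X'$, one of which has negligible seminorm. When $|\sigma(\zeta')|\le C$,

$$n^{-3}\operatorname{Tr}XG_\zeta X'G_{\zeta'}^2\quad\text{is negligible.}\tag{15}$$

By the Cauchy–Schwarz inequality it suffices to estimate $\sum_{i,l}|X_{il}|^2|G_{\zeta,i}||G_{\zeta',l}|^2$ for each of the two matrices. For any bounded $X$ this sum is $O(n^3)$. On the event $|x-E|\le T\eta$, which has probability $1-O(1/T)$, we have $|G_{\zeta,i}|\le CT^2n\eta\,\Omega_i+C/\eta$. Also $\mathbb E_x|G_{\zeta',l}|^2\le Cn\Omega_l$. The mean of the sum on this event is therefore at most $Cn^3(T^2[X]_2^2+1/(n\eta))$. Taking $T$ to be a small power of $M$ proves Eq. (15).

Now let $a_1,a_2,a_3$ be the functions $f_X$ for $X=P_1$, $P_2$ and $Y_0/(2v_0n)$, and let $\tau_j$ be the corresponding values of $\tau(X)$. Put $\mathcal Q=a_1a_2+a_3$. Integration by parts in $Z$ gives the exact identity

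$$\mathbb E[\mathcal Q(z)\Psi]=\frac1{2n^2}\,\mathbb E[\mathcal D\Psi],\tag{16}$$

where $\mathcal D$ differentiates in the complex direction $P_1G(z)P_2+P_2G(z)P_1$.

Take first $z=z_0$ and $\Psi=1$, and average over $Z$ only. Then $\mathcal Q(z_0)$ has conditional mean zero. By the Poincaré inequality each $a_j(z_0)$ has conditional standard deviation $\lesssim\epsilon^{-2}/M$, and $|a_1(z_0)|,|a_2(z_0)|\lesssim1/\epsilon$. So $\mathcal Q(z_0)$ is negligible.

Put $b_j=\operatorname{Re}a_j(z_0)$. We have

$$|G(z_0)|\le C\sum_{\eta\le2^l\eta\le g^2}\operatorname{Im}G(E+i2^l\eta)+C/g^2 .$$

Together with Lemma 5 and $\operatorname{rank}P_j\lesssim M$, this gives $|b_j|\lesssim1$. Also $|\tau_j|\lesssim1$. By Proposition 7 and Eq. (14), up to negligible errors,

$$a_j(x+\zeta/n)=\tau_j\sigma(\zeta)+b_j,\qquad a_j(z_0)=i\tau_j+b_j.\tag{17}$$

The real polynomial $(\tau_1\sigma+b_1)(\tau_2\sigma+b_2)+\tau_3\sigma+b_3$ is thus negligible at $\sigma=i$. Its coefficients therefore differ negligibly from those of $\tau_1\tau_2(\sigma^2+1)$. For bounded $\sigma(\zeta)$ we conclude, using also Eq. (15), that

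$$\mathcal Q(x+\zeta/n)=\tau_1\tau_2\,(\sigma(\zeta)^2+1),\qquad\frac{\mathcal D\sigma(\zeta')}{2n^2}=-\tau_1\tau_2\,K(\zeta,\zeta'),\tag{18}$$

up to negligible errors. Here we used $K(\zeta,\zeta')=n^{-3}\operatorname{Tr}G_\zeta G_{\zeta'}^2$.

Let $\Phi$ be a smooth, compactly supported function of finitely many values $\sigma(\zeta_j)$. We assume that the set of $\zeta_j$ contains $\zeta$ and is closed under conjugation, and we use Wirtinger derivatives. Insert in Eq. (16)

$$z=x+\zeta/n,\qquad\Psi=\Phi\prod_{j=1}^3\chi(a_j(z)/T),$$

where $\chi$ is a smooth cutoff equal to one near zero and $T$ is a large power of $\log V$.

On the support of $\Phi$ we have $\|G_{\zeta_j}\|_{\rm HS}\le Cn$. Hence $n^{-2}\mathcal D\Psi=O(1+\|Y_0\|/g^2)$ and $\mathcal Q\Psi=O(T^2)$. By Eq. (17), the cutoffs are inactive outside an event of probability $O(M^{-c})$. All exceptional events therefore contribute $o(1)$. Equation (18) shows that every subsequential limit of $\sigma$ satisfies Eq. (2) for these $\Phi$.

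It remains to allow polynomials. Write $\sigma=\sigma(\zeta)$ and take $\Phi=\bar\sigma^2(1+|\sigma|^2)^\gamma\chi(\sigma/T)$ in the limiting identity. Since $|K(\zeta,\zeta')|\le C|\sigma|$, letting $T\to\infty$ gives

$$\mathbb E\,|\sigma|^4(1+|\sigma|^2)^\gamma\le C\,\mathbb E(1+|\sigma|^2)^{\gamma+1}.$$

Induction from $\gamma=-1$ shows that all moments are finite. Dominated convergence extends Eq. (2) to products. By Ref. [7], the poles form the sine process of density $1/\pi$.

*Proof of Theorem (a).* Since $\eta\ll\eta_1$, Proposition 4 transfers this convergence from $H_{\rm red}$ to $H/u_0$. Now average over $(E,\phi)$. The energy $u_0x$ is independent of the gauge field, and its law tends in total variation to the uniform law on $J$. Also $\rho(u_0x)/\rho(E)\to1$ in probability. With Lemma 1 this proves the statement on the point process.

Let $0\le f\le1$ be continuous. Let $F_T(E)$ be $1/T$ times the sum of $f(s_j)$ over the spacings contained in the unfolded window $V\mathcal N(E)+[0,T]$. By the convergence just proved and the ergodicity of the sine process, $F_T(E)\to\int f\,dP_{\rm GUE}$ in probability, as $V\to\infty$ and then $T\to\infty$.

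A given spacing lies in the window for a set of left ends of length at most $T$. Hence

$$\int f\,dP_V\ge2\int_0^2F_T(E)\,\rho(E)\,dE .$$

Since $2\int\rho=1$, we obtain $\int f\,dP_V\ge\int f\,dP_{\rm GUE}-o(1)$ in probability. The same bound for $1-f$, together with the fact that $P_V$ has mass at most one, gives convergence. ∎

## 4. Conclusion

We have located the transition between regular and chaotic fermion spectra in quenched compact QED. It occurs at $\beta=V$ up to logarithms. Just below this value, and down to $V^{1-\delta}$, the spacing distribution tends to the exact GUE law, although the gauge field becomes arbitrarily weak. Above it the eightfold free multiplets survive. This supplies a scaling analysis of the kind left open in Ref. [3], with the Wilson action and the full staggered operator.

The exponent $\delta$ obtained here is small, and the proof does not cover fixed $\beta$, where the simulations of Refs. [2, 3] were made. At stronger coupling the momentum transfers in the relevant shell cease to be distinct, so the reduction to independent blocks fails. The methods of Ref. [6] may help there. We have also not determined the crossover law at $\beta\asymp V$ or the statistics of the multiplet centers, and the classical Lyapunov exponents of Ref. [3] are not treated.
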